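\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\qed}{\hspace{0.1in}\rule{1.5mm}{3.5mm}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}{Theorem}
\newcommand{\vi}{\vskip 0.1in\noindent}
\newcommand{\bz}{\mathbb Z}
\newcommand{\bn}{\mathbb N}
\newcommand{\bt}{\mathbb T}
\newcommand{\bE}{\mathbf E}
\newcommand{\cF}{\mathcal F}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{The isomorphism problem for factors of\\ Bernoulli shifts over nonamenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\vi
{\em ABSTRACT:} We prove that the factors of a Bernoulli shift over a countable nonamenable group cannot be classified. Their isomorphism relation is complete analytic, and even the $\{0,1\}$-valued factors admit no classification by countable structures.
\vi
{\em 2020 AMS CLASSIFICATION NUMBERS:} 37A35, 37A15, 03E15

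\section{Introduction}
{\bf Ornstein's classification theorem} \cite{OW}
\vi
{\em Let $\Gamma$ be a countably infinite amenable group, and let $Y$ and $Y'$ be essentially free factors of Bernoulli shifts over $\Gamma$. Then $Y$ and $Y'$ are isomorphic if and only if
$$h(Y)=h(Y')\,,$$
where $h$ is the Kolmogorov--Sinai entropy.}
\vi
Ornstein proved this for $\bz$. The amenable case is due to Ornstein and Weiss, who also noticed that over the free group of rank two the coboundary map takes the $2$-shift onto the $4$-shift. Elek \cite{E} used coboundary maps to show that no entropy obeys Yuzvinskii's addition formula over a group of finite type with nonzero Euler characteristic; see \cite{GS} for later developments. Bowen's sofic entropy \cite{B1} gives up the addition formula, but it still distinguishes Bernoulli shifts. One may therefore hope that some notion of entropy, perhaps together with cohomology groups, classifies their factors.

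We show that this hope fails for every nonamenable group. No Borel assignment of numbers, countable groups or other countable structures classifies these factors, and isomorphism between them is not a Borel relation. Thus the classifiability of the free factors of Bernoulli shifts characterizes amenability.

The coboundary map is again at the root of the matter. A coboundary defines a finite cover which is disconnected if one knows its primitive, and which is an expander if one sees only the coboundary. The first property lets us build a certain process from independent variables. The second prevents that process from being deformed. As a result we can prescribe which compact connected abelian groups commute with the action.

\section{The axioms for a lock}
From now on $\Gamma$ is a countable nonamenable group. A {\em system} is a measure preserving action of $\Gamma$ on a standard probability space. All measures are denoted by $\mu$, and null sets are ignored. The Polish group of automorphisms of a system $Y$ is $\Aut(Y)$, and $\Aut_0(Y)$ is the closure of the path component of the identity. An {\em observable} is a measurable function with countable range, and $d(f,f')=\mu(f\ne f')$. We identify sets and functions on a factor with their pullbacks.

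A system is {\em FIID} if it is a factor of a Bernoulli shift. An extension $W\to Z$ is {\em FIID over $Z$} if, for some Bernoulli shift $B$, there is a factor map $Z\times B\to W$ over $Z$. Such extensions are closed under composition, countable towers and countable relatively independent products. We fix a product
$$\Omega=\Omega_1\times\Omega_2\times\Omega_3$$
of three nontrivial Bernoulli shifts whose alphabets have total Shannon entropy less than $1/10$. A {\em base} is an extension of $\Omega$ which is FIID over $\Omega$.

A {\em deformation} of a system $Y$ is a family of factor maps $\psi_t:W\to Y$, $0\le t\le t_0$, where $t_0>0$, with two properties: $W$ is FIID over $Y$ by means of $\psi_0$, and $t\mapsto f_t=f\circ\psi_t$ is $d$-continuous for every observable $f$ on $Y$. We write
$$\|f\|_\tau=\max_{t\le\tau}d(f_t,f_0)\,.$$
This is a continuous nondecreasing function of $\tau$ which vanishes at $0$. The deformation {\em fixes} a factor $Z$ of $Y$ if the induced maps $W\to Z$ are equal for all small $t$. If $Y$ is FIID over a factor $Y'$, then a deformation of $Y$ induces one of $Y'$.

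Consider a Bernoulli shift $B_0$ and a Borel function $\Theta$ from $\Omega\times\{0,1\}^{\bn\times\Gamma}\times B_0$ to a standard Borel space. Let $Z$ be a base and let $\bE=(E_n)_{n\ge0}$ be a sequence of measurable subsets of $Z$. We denote by $Z\langle\bE\rangle$ the factor of $Z\times B_0$ generated by $Z$ and the function
$$(z,b)\mapsto\Theta\big(\omega(z),(1_{E_n}(gz))_{n,g},b\big)\,,$$
where $\omega(z)$ is the image of $z$ in $\Omega$. An automorphism of $Z$ which is trivial on $\Omega$ and preserves every $E_n$ extends to $Z\langle\bE\rangle$, by acting trivially on $B_0$. We call $\Theta$ a {\em lock} if the following hold for all $Z$ and $\bE$.
\vi
(A1)\quad $Z\langle\bE\rangle$ is generated over $Z$ by an observable of Shannon entropy less than $1/10$.
\vi
(A2)\quad For every deformation of $Z\langle\bE\rangle$ there is $\tau>0$ with $\lim_n\|1_{E_n}\|_\tau=0$.
\vi
(A3)\quad $Z\langle\bE\rangle$ is the inverse limit of factors $Z=Z_0\leftarrow Z_1\leftarrow\cdots$ such that every deformation of $Z\langle\bE\rangle$ which fixes $Z$ fixes each $Z_j$.
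\vi
(A4)\quad There are numbers $\eps_n>0$, depending only on $\Theta$, such that $Z\langle\bE\rangle\cong Z\langle\bE'\rangle$ whenever $\mu(E_n\triangle E'_n)\le\eps_n$ for all large $n$.
\vi
We construct a lock in Section 5. Here we fix one and draw two consequences from the axioms.

Let $X$ be a base, and let a compact metrizable abelian group $K$ act on it through a continuous homomorphism $K\to\Aut(X)$, trivially on $\Omega$. Suppose that every character $\chi\in\widehat K$ has an eigenfunction $e_\chi$ of modulus one, so that $e_\chi\circ k=\chi(k)e_\chi$. Take a finite or countable family of sequences $\bE^i$ in $X$. Call a set {\em recurrent} if it is $K$-invariant and occurs infinitely often in some $\bE^i$. Suppose that the recurrent sets generate the factor $X/K$ of all $K$-invariant sets. Then we call the relatively independent product $Y$ of the extensions $X\langle\bE^i\rangle\to X$ a {\em locked system} over $(X,K)$. It is FIID, and it is FIID over each $X\langle\bE^i\rangle$.

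We use the following remark twice. Let $W$ be ergodic and let $\psi,\psi':W\to X$ be factor maps which agree on $X/K$. Then
\begin{equation}\label{galois}
\psi'=k\circ\psi\quad\mbox{for a unique }k\in K\,.
\end{equation}
Indeed, the functions $(e_\chi\circ g)/e_\chi$ and $e_\chi e_{\chi'}/e_{\chi\chi'}$ are $K$-invariant. So the ratio $(e_\chi\circ\psi')/(e_\chi\circ\psi)$ is $\Gamma$-invariant, hence constant, and it is multiplicative in $\chi$. Thus it equals $\chi(k)$ for a unique $k$. Since $X/K$ and the $e_\chi$ generate $X$, (\ref{galois}) follows.

\begin{prop}\label{paths}
Let $Y$ be a locked system over $(X,K)$. Every $\alpha\in\Aut_0(Y)$ acts on $X$ as an element $\bar\alpha$ of $K$, and $\alpha\mapsto\bar\alpha$ is a continuous homomorphism. If a path $(\alpha_t)$ starts at the identity and every $\bar\alpha_t$ is trivial, then the path is constant.
\end{prop}
{\bf Proof:} Let $(\alpha_t)$ be a path starting at the identity. For each $s$, the families $t\mapsto\alpha_{s+t}$ and $t\mapsto\alpha_{s-t}$ are deformations, where they are defined. If $E$ is recurrent, then $t\mapsto\alpha_t^{-1}E$ is locally constant by (A2), and so it is constant. Hence $\Aut_0(Y)$ acts trivially on $X/K$, and (\ref{galois}) defines $\bar\alpha$. Continuity follows from $\chi(\bar\alpha)=\langle e_\chi\circ\alpha,e_\chi\rangle$.

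If all the $\bar\alpha_t$ are trivial, the same argument with (A3) shows that $\alpha_t$ is trivial on each factor $Z_j$ of each $X\langle\bE^i\rangle$. These factors generate $Y$. \qed

\begin{prop}\label{cancel}
Let $Y$ be a locked system. Suppose that $Y\times B'=Y'\times B$, where $B$ and $B'$ are Bernoulli shifts, possibly trivial, and $Y'$ is any system. Then the factor $Y$ is contained in the factor $Y'$.
\end{prop}
{\bf Proof:} Using an independent Bernoulli shift, attach to every site of $B$ a spare letter and a uniform time in $[0,1]$. Let $\nu_t$ be the factor map onto $Y'\times B$ which substitutes the spare letters at the sites whose time is less than $t$. Composing with the projection to $Y$ gives a deformation $(\psi_t)$ of $Y$.

Let $f=\sum_{j\ge0}f^{(j)}$ be the orthogonal (Hoeffding) decomposition of $f\in L^2(Y'\times B)$ by degree in the letters of $B$. Then
\begin{equation}\label{noise}
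\langle f\circ\nu_t,f\circ\nu_0\rangle=\sum_j(1-t)^j\|f^{(j)}\|_{L^2}^2\,.
\end{equation}
So $f$ is $Y'$-measurable if $f\circ\nu_t=f\circ\nu_0$ for a single $t>0$. By (A2), the recurrent sets are $Y'$-measurable, and therefore all the $\psi_t$ agree on $X/K$. By (\ref{galois}), $\psi_t=k_t\circ\psi_0$ on $X$. For $f=e_\chi$, formula (\ref{noise}) gives $\chi(k_t)\ge0$, so $k_t$ is trivial. Now (A3) and (\ref{noise}) show that all of $Y$ is $Y'$-measurable. \qed

\section{Classification by countable structures}
An equivalence relation $\sim$ on a standard Borel space {\em Borel reduces} to another one, $\approx$, if there is a Borel map $F$ such that $x\sim y$ if and only if $F(x)\approx F(y)$. It is {\em classifiable by countable structures} if it Borel reduces to the isomorphism relation of the countable structures of some countable language \cite{H}. This includes classification by a real number, by a sequence of real numbers, and by a sequence of countable groups.

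Let $\cF$ be the Polish space of measurable functions $\varphi:[0,1]^\Gamma\to[0,1]$, with convergence in product Lebesgue measure. Let $\cF_2$ be the closed subspace of $\{0,1\}$-valued functions. Each $\varphi$ generates a factor $Y_\varphi$, and every FIID system arises in this way. Write $\varphi\cong\varphi'$ if $Y_\varphi$ and $Y_{\varphi'}$ are isomorphic. This is an analytic equivalence relation.

\begin{theo}
Let $\Gamma$ be a countable nonamenable group.
\begin{itemize}
\item[(a)] The isomorphism relation of the countable structures of any countable language Borel reduces to $\cong$ on $\cF$. In particular, $\cong$ is a complete analytic subset of $\cF\times\cF$, and it is not Borel.
\item[(b)] The relation $\cong$ on $\cF_2$ is not classifiable by countable structures.
\item[(c)] The systems used for (a) and (b) are essentially free and have no nontrivial Bernoulli direct factor. If two of them become isomorphic after multiplication by Bernoulli shifts, then they are isomorphic.
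\end{itemize}
\end{theo}

Some comments on related work are in order. All nontrivial Bernoulli shifts over $\Gamma$ factor onto each other \cite{B4}, so all our examples are factors of the $2$-shift. For general ergodic transformations, the analogues of non-Borelness and of (b) are due to Foreman, Rudolph and Weiss \cite{FRW} and to Hjorth \cite{H2}. Gardella and Lupini \cite{GL} proved non-Borelness for free ergodic actions of nonamenable groups. Our theorem concerns the much smaller class which, for amenable groups, is classified by one number.

The closest earlier result is Popa's \cite{P1}. For infinite groups with Property (T), among others, he computed the first cohomology of $K^\Gamma/K$ and obtained continuum many nonisomorphic factors of Bernoulli shifts; see also \cite{A}. For perfect groups of this kind his computation can replace our construction in (a). His invariant is a countable group, so it cannot give (b). It also says nothing about free groups, over which $K^\Gamma/K$ is Bernoulli. For free groups, the question whether all factors of Bernoulli shifts are Bernoulli appears in \cite{B2}, and a negative answer is contained in the theorem.

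If $\Gamma$ is sofic, our systems have completely positive entropy by \cite{Ke}, so by (c) they fail the weak Pinsker property. Earlier counterexamples to that property are in \cite{B5,ABS}. Part (a) uses an infinite alphabet, and we do not decide whether $\cong$ is Borel on $\cF_2$.

Several ideas in the proof are borrowed. Playing a deformation against a spectral gap is Popa's method \cite{P2}. Our use of the intermediate value theorem is modelled on the overlap argument of Gamarnik and Sudan \cite{GaS}. The basic step of Proposition \ref{amp} is the expander code argument of Sipser and Spielman \cite{SS}. Inverse limits of Ornstein--Weiss maps were used by Bowen \cite{B6}.

\section{Expanders and amplifiers}
An {\em expander} is a finite measure space $S$ with invertible measure preserving maps $\theta_1,\dots,\theta_r$ such that
$$\sum_j\int|f\circ\theta_j-f|^2\ge\gamma\int|f|^2\quad\mbox{for all }f\in L^2(S)\mbox{ of mean zero}\,.$$
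Here $r\ge4$ and $0<\gamma\le1/66$ are fixed so that some $r$ elements of $\Gamma$ make every FIID system an expander. This is possible because $\Gamma$ is nonamenable and the mean zero functions on a Bernoulli shift form a subrepresentation of a multiple of $\ell^2(\Gamma)$. Shorter lists of maps are padded with the identity. A factor of an expander is an expander.

A {\em translation} is a measurable bijection between subsets of $\Omega$ of the form $\omega\mapsto g(\omega)\omega$, with $g(\omega)\in\Gamma$. Translations preserve measure and lift to every extension. By ergodicity, any two sets of equal measure are related by a translation. We use the same word for each $\Omega_i$.

We need two results of Bowen \cite{B4}, which extend work of Gaboriau and Lyons and of Ball. {\em Every nontrivial Bernoulli shift over $\Gamma$ carries an essentially free action of the free group $F_2$ by translations, and it factors onto every Bernoulli shift over $\Gamma$.}

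\begin{prop}\label{exp}
Let $A\subset\Omega$ have measure $1/N$, where $N$ is an integer. There are four translations of $A$ onto itself whose lifts make $A$ an expander in every base.
\end{prop}
{\bf Proof:} It is enough to treat one set of measure $1/N$, and bases of the form $X=\Omega\times B$ with $B$ Bernoulli. For $i=1,2$ choose $A_i\subset\Omega_i$ of measure $1/N$. Let $a_i,b_i$ be the first return maps to $A_i$ of the two generators of a free $F_2$-action on $\Omega_i$. At each point, a nontrivial reduced word in $a_i,b_i$ equals a nontrivial reduced word in the original generators. So $a_i,b_i$ define a free action of $F_2$ on $A_i$, say $w\omega=g(w,\omega)\omega$.

Write $X=\Omega_i\times B_i$. The representation of $F_2$ on $L^2(A_i\times B_i)\ominus L^2(A_i)$ embeds in a multiple of $L^2(A_i\times\Gamma)$, where $w(\omega,h)=(w\omega,g(w,\omega)h)$. This action is free and preserves $h^{-1}\omega$, so the points of an orbit have distinct coordinates $h$. Hence it has a measurable fundamental domain, and $L^2(A_i\times\Gamma)$ is a multiple of $\ell^2(F_2)$. The adjacency operator of the $4$-regular tree has norm $2\sqrt3<7/2$. Therefore, for $f\in L^2(A_i\times B_i)$,
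\begin{equation}\label{kesten}
\int|f-\mathbb E(f|\Omega_i)|^2\le2\int\big(|f\circ a_i-f|^2+|f\circ b_i-f|^2\big)\,.
\end{equation}

Next we match $A_1$ with $A_2$ inside $\Omega$. Cut $\Omega_i$ into $N$ sets of equal measure and translate each onto $A_i$. This gives an $N$-to-one map $T_i$, which we lift to $\Omega$. Choose $J\subset\Omega_3$ of measure $1/(4N)$ with independent $\Gamma$-translates. Let $J'\subset\Omega$ consist of the points of $J$ whose $T_1$-fibre and $T_2$-fibre contain no other point of $J$. Then
$$\mu(J'\,|\,\Omega_1\times\Omega_2)\ge\frac1{4N}\Big(1-\frac{2N}{4N}\Big)=\frac1{8N}\,.$$
Both $T_i$ are injective on $J'$. Put $\phi(T_1\omega)=T_2\omega$ for $\omega\in J'$, and extend $\phi$ to a translation $A_1\to A_2$ in $\Omega$. Our four maps are $a_1$, $b_1$, $\phi^{-1}a_2\phi$ and $\phi^{-1}b_2\phi$.

Normalize the measures on $A_1$ and $A_2$. Let $f\in L^2(A_1\times B_1)$ have mean zero, and let $\mathcal E=\sum_j\int|f\circ\theta_j-f|^2$ for these four maps. Put $f_1=\mathbb E(f|\Omega_1)$ and $f_2=\mathbb E(f\circ\phi^{-1}|\Omega_2)$. By (\ref{kesten}), both $f_1$ and $f_2\circ\phi$ are within $\sqrt{2\mathcal E}$ of $f$ in $L^2$. Since $\Omega_1$ and $\Omega_2$ are independent,
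$$8\mathcal E\ge\int|f_1-f_2\circ\phi|^2\ge N\int_{J'}|f_1(T_1\omega_1)-f_2(T_2\omega_2)|^2\,d\mu\ge\frac18\int|f_1|^2\,.$$
Thus $\int|f|^2=\int|f-f_1|^2+\int|f_1|^2\le66\,\mathcal E$. \qed

\vi
For any $d$-continuous path $f=(f_t)_{t\le\tau}$ of functions we again write $\|f\|_\tau=\max_td(f_t,f_0)$. A {\em block code} on an expander is a map of the form $(\Psi f)(s)=\Psi((f(ws))_{w\in F})$, where $F$ is a finite set of words in the $\theta_j^{\pm1}$. In the next proposition it is essential that $V$ and $\eta$ do not depend on $\Sigma$ and $M$.

\begin{prop}\label{amp}
There are a finite abelian group $V$ and $\eta>0$ with the following property. For every finite set $\Sigma$ and every $M>0$ there is a block code $\Psi$ from $\Sigma$-valued to $V$-valued functions such that
$$\|\Psi f\|_\tau\ge\min\big(\eta\mu(S),M\|f\|_\tau\big)$$
for every expander $S$ and every continuous path $f$ on $S$.
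\end{prop}
We call $\Psi$ an {\em amplifier} of gain $M$.
\vi
{\bf Proof:} We may assume $\mu(S)=1$. A suitable power of the lazy random walk operator has the form $\xi\mapsto\frac1D\sum_{i=1}^D\xi\circ w_i$ and has norm at most $1/64$ on the mean zero functions of every expander. Choose a finite field $\mathbb F$ with at least $5D$ elements. Over $\mathbb F$ there is a $D\times4D$ matrix all of whose square submatrices are invertible, namely a Cauchy matrix. Put $V=\mathbb F^D$ and $\eta=2^{-11}$.

Think of $(s,i)\in S\times\{1,\dots,D\}$ as an edge from $s$ to $w_is$, and give the edges the product probability measure. A $V$-valued function on $S$ is an $\mathbb F$-valued function on the edges. Let $\rho$ be the measure of the set of edges on which two such functions differ, so that $d/D\le\rho\le d$. Given two $V$-valued functions $f,h$, collect their $4D$ values on the $2D$ edges at $s$ and apply the matrix. Call the result $C(f,h)(s)\in V$.

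Suppose that the pairs $(f,h)$ and $(f',h')$ differ on a set of edges of measure $e\le2\eta$. Call these edges bad. Call a point heavy if it meets more than $D/8$ bad edges, counted with multiplicity. The heavy points have measure at most $16e\le1/64$. So the edges with two heavy ends have measure at most $16e(1/64+16e)\le e/2$.

It follows that the points which meet a bad edge and are not heavy have measure at least $4e$. At such a point, between $1$ and $D/4$ inputs of the matrix change. If $j\ge1$ inputs change, then fewer than $j$ outputs stay the same. Hence
$$\rho\big(C(f,h),C(f',h')\big)\ge3e\,.$$

For a path $f$ write $|f|=\max_t\rho(f_t,f_0)$. Given two paths, apply the last inequality at a time when $\max(\rho(f_t,f_0),\rho(h_t,h_0))$ equals $\min(\eta,\max(|f|,|h|))$. Such a time exists by continuity. We get
$$|C(f,h)|\ge\min\big(\eta,2\max(|f|,|h|)\big)\,.$$
Now embed $\Sigma$ in some $V^b$. One of the $b$ coordinates of a $\Sigma$-valued path $f$ has $|\cdot|\ge\|f\|_\tau/(bD)$. Choose $m$ with $2^m\ge\max(b,bDM)$. Put these coordinates, padded with zeros, at the leaves of a binary tree of depth $m$, and apply $C$ at each inner vertex. The function at the root is the required $\Psi f$. \qed

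\vi
A block code built from translations depends on the point at which it is applied, so it moves under a deformation. To keep track of this, call an observable $Q$ a {\em program} if its values are maps $\Sigma^\Gamma\to V$ which depend on finitely many coordinates. Put
$$Q[f](z)=Q(z)\big((f(gz))_{g\in\Gamma}\big)\,.$$
The map $f\mapsto Q[f]$ is uniformly continuous for $d$, with a modulus which depends only on the distribution of $Q$. Along a deformation we have $(Q[f])_t=Q_0[f_t]$ wherever $Q_t=Q_0$. Therefore
\begin{equation}\label{frozen}
\max_{t\le\tau}d\big(Q_0[f_t],Q_0[f_0]\big)\le\|Q[f]\|_\tau+\|Q\|_\tau\,.
\end{equation}

Let $A\subset\Omega$ have measure $1/N$, and choose translations $\sigma_i$ such that the sets $\sigma_1A,\dots,\sigma_NA$ partition $\Omega$. Given a $\Sigma$-valued observable $f$, apply an amplifier of gain $N$ to the function $(f\circ\sigma_i)_i$ on the expander $A$ of Proposition \ref{exp}, and extend the result by zero. This operation is given by a program $Q$ on $\Omega$, which we call a {\em probe on $A$}. By (\ref{frozen}), every deformation of a base satisfies
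\begin{equation}\label{probe}
\|Q[f]\|_\tau+\|Q\|_\tau\ge\min\big(\eta\mu(A),\|f\|_\tau\big)\,.
\end{equation}

\section{The construction of a lock}
The lock is a tower of extensions of the following kind.

\begin{prop}\label{floor}
Let $\zeta>0$, finite sets $\Sigma_n$ and numbers $\kappa_n>0$ be given. To every base $Z$ and every sequence $f=(f_n)$ of $\Sigma_n$-valued observables on $Z$ one can assign an extension $Z[f]$, generated over $Z$ by observables $w_n$ with values in fixed finite sets. The $w_n$ are fixed Borel functions of $\omega(z)$, of $(f_n(gz))_{n,g}$ and of an independent Bernoulli shift. The following hold.
\begin{itemize}
\item[(i)] $Z[f]$ is generated over $Z$ by an observable of entropy less than $\zeta$.
\item[(ii)] For every deformation of $Z[f]$ there is $\tau>0$ with $\|f_n\|_\tau\le\kappa_n$ for all $n$.
\item[(iii)] There are numbers $\rho_n>0$, independent of $Z$ and $f$, such that two factor maps $\psi,\psi':W\to Z[f]$ are equal if they agree on $Z$ and $d(w_n\circ\psi,w_n\circ\psi')\le\rho_n$ for all $n$.
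\item[(iv)] For every positive sequence $(\eps'_n)$ there is a positive sequence $(\eps_n)$ such that the following holds for all $Z,f,f'$. If $d(f_n,f'_n)\le\eps_n$ for all large $n$, then there is an isomorphism $Z[f]\cong Z[f']$ over $Z$ under which $d(w_n,w'_n)\le\eps'_n$ for all large $n$. This isomorphism does not depend on $(\eps'_n)$.
\end{itemize}
\end{prop}
{\bf Proof:} {\em Step 1: the programs.} Let $A\subset\Omega$ have measure $a$, the reciprocal of a large integer. The integers $k_n\ge2$ will be chosen in Step 2. Put
$$\beta=a\eta/4\,,\qquad\delta_n=\beta/k_n^2\,.$$
Choose $A''_n\subset A'_n\subset\Omega$ with $\mu(A'_n)=a/k_n$ and $\mu(A''_n)=a/k_n^2$. Let $Q$ be a probe on $A$ with input alphabet $V$. Let $R_n$ be a probe on $A''_n$ with input alphabet $V^2$.

We work on $Z\times B$, where the letter of the Bernoulli shift $B$ has the following independent uniformly distributed entries:
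$$u_0^*\in V^2\,,\qquad x_n\in\bz_{k_n}\,,\qquad\lambda_n\in\Big\{v\in V^{\bz_{k_n}}:\sum_iv_i=0\Big\}\qquad(n\ge0)\,.$$
We regard them as observables. We set $u_0^*$ to zero off $A$, and $\lambda_n$ to zero off $A''_n$.

Let $\theta_1,\dots,\theta_4$ be the translations of $A'_n$ given by Proposition \ref{exp}. Let $c_n=(c_{n,j})_{j\le4}$ be the coboundary of $x_n$. That is, $c_{n,j}=x_n\circ\theta_j-x_n$ on $A'_n$, and $c_n=0$ elsewhere. The {\em $n$-th cover} is the space $A'_n\times\bz_{k_n}$, of total measure $a$, with the maps
$$(s,i)\mapsto\big(\theta_js,\;i+c_{n,j}(s)\big)\,.$$
It makes sense over every system which contains $\Omega$ and $c_n$.

An observable $L$ with values in $V^{\bz_{k_n}}$ defines the function $(s,i)\mapsto L(s)_i$ on the cover. Apply to it an amplifier of gain $3k_n^2$. Then move the result to $A$, using $k_n$ translations whose images of $A'_n$ partition $A$, and extend it by zero. The outcome is $\Phi_n[L]$ for a program $\Phi_n$ on the factor generated by $\Omega$ and $c_n$.

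Let $q_n=(R_n,\Phi_n,1_{A'_n})$. Let $p_n$ be a finite-valued function of $q_n$ with $d(p_n,q_n)\le\delta_n/4$. Let $H_n$ be an amplifier of gain $M_n=6\beta/\min(\delta_n,\kappa_n)$, formed with our $r$ fixed elements of $\Gamma$. Put
$$h_n=Q\big[H_n(p_n,f_n)\big]\,.$$

\vi
{\em Step 2: the process.} For $v\in V$, let $\iota_iv\in V^{\bz_{k_n}}$ have $v$ in place $i$ and zeros elsewhere. Define recursively
\begin{align*}
u^*_{n+1}&=u_n^*-\big(\Phi_n[\lambda_n],\,h_n\big)\,,\\
\ell_n&=\lambda_n+\iota_{x_n}R_n[u^*_{n+1}]-\iota_0R_n[u^*_{n+1}]\,.
\end{align*}
Condition on $Z$ and on all the processes $x_j$. Then the processes $u_n^*$ and $\lambda_n$ take values in compact abelian groups. Each of the two formulas translates one process by a function of the other, and so it preserves the product of the Haar measures. By induction:
\vi
$(*)$\quad {\em Given $Z$ and the processes $x_j$, the processes $\ell_0,\dots,\ell_{m-1}$, $u_m^*$, $\lambda_m,\lambda_{m+1},\dots$ are independent and Haar distributed.}
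\vi
For a $V^2$-valued observable $v$ put
$$P_nv=v+\big(\Phi_n[\ell_n+\iota_0R_n[v]],\;h_n\big)\,,\qquad P_{n,m}=P_nP_{n+1}\cdots P_{m-1}\,.$$
These operators involve $c_n$ and $\ell_n$, but they do not otherwise involve $x_n$.

Over $Z\times B$, the graph of $x_n$ is an invariant subset of the $n$-th cover, and its measure is $a/k_n$. The functions $\ell_n+\iota_0R_n[u^*_{n+1}]$ and $\lambda_n$ agree off this graph. Hence so do their images under the amplifier, and
\begin{equation}\label{small}
d(P_nu^*_{n+1},u_n^*)\le1/k_n\,.
\end{equation}

The operator $P_{n,m}$ has a modulus of uniform continuity which depends only on the distributions of $R_j$ and $\Phi_j$ for $j<m$. So we can choose $\rho_0,k_0,\rho_1,k_1,\dots$ in this order, independently of $Z$ and $f$, such that $0<\rho_m\le2^{-m}$, $k_m\ge1/\rho_m$ and
\begin{equation}\label{modulus}
d(v,v')\le2\rho_m\quad\Longrightarrow\quad d(P_{n,m}v,P_{n,m}v')\le2^{n-m}\rho_n\qquad(n<m)\,.
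\end{equation}
At each step $k_m$ may be taken as large as we like. By (\ref{small}), (\ref{modulus}) and the Borel--Cantelli lemma, the limits $u_n=\lim_mP_{n,m}u_m^*$ exist almost surely. They satisfy
\begin{equation}\label{limit}
d(u_n,u_n^*)\le2\rho_n\,,\qquad u_n=P_nu_{n+1}\,.
\end{equation}
Let $w_n=(u_n,c_0,\ell_0,\dots,c_{n-1},\ell_{n-1})$, and let $Z[f]$ be the factor generated by $Z$ and the $w_n$. Writing $L_n=\ell_n+\iota_0R_n[u_{n+1}]$, we have
\begin{equation}\label{rel}
u_n-u_{n+1}=\big(\Phi_n[L_n],h_n\big)\,,\qquad\sum_i(L_n)_i=R_n[u_{n+1}]\,.
\end{equation}

\vi
{\em Step 3: proof of (i).} By (\ref{rel}), the observables $u_0$, $c_n$ and $L_n$ generate $Z[f]$ over $Z$. They vanish off sets of measure $a$, $a/k_n$ and $a/k_n^2$ respectively. They take at most $|V|^2$, $k_n^4$ and $|V|^{k_n}$ values. If $a$ is small and the $k_n$ grow fast, the sum of their entropies is less than $\zeta$. Their join is then essentially countable and has entropy less than $\zeta$.

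\vi
{\em Step 4: the covers are expanders.} By $(*)$, for $m>n$ the joint law of $Z$, the $x_j$, $\ell_0,\dots,\ell_{m-1}$ and $u_m^*$ is unchanged when one constant is added to the whole process $x_n$. This addition changes none of the $c_j$, and hence none of the $P_{j,m}u_m^*$. Letting $m\to\infty$, we see that the observable $x_n$ is uniformly distributed and independent of $Z[f]$.

Let $W=Z[f]\times B'$ with $B'$ Bernoulli, and let $\pi:Z\times B\times B'\to W$ be the factor map. By the independence just proved, $s\mapsto(\pi s,x_n(s))$ takes the normalized measure on $A'_n\subset Z\times B\times B'$ to the normalized measure on the $n$-th cover over $W$. It also intertwines the four maps. Its domain is an expander by Proposition \ref{exp}. So the $n$-th cover over $W$ is an expander. Passing to factors, the same holds for every $W$ which is FIID over $Z[f]$.

\vi
{\em Step 5: proof of (ii).} Take a deformation of $Z[f]$. For every $\sigma$ we have three inequalities, in which $\|\cdot\|$ means $\|\cdot\|_\sigma$:
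\begin{align}
\|h_n\|+\|Q\|&\ge\min\big(4\beta,\;M_n\|(p_n,f_n)\|\big)\,,\label{i1}\\
\|\Phi_n[L_n]\|+\|\Phi_n\|&\ge\min\big(4\beta,\;3k_n^2(\|L_n\|-\|1_{A'_n}\|)\big)\,,\label{i2}\\
\|R_n[u_{n+1}]\|+\|R_n\|&\ge\min\big(4\delta_n,\;\|u_{n+1}\|\big)\,.\label{i3}
\end{align}
The third is (\ref{probe}). The first is (\ref{probe}) combined with Proposition \ref{amp} for $H_n$. The second follows from Step 4, Proposition \ref{amp} and (\ref{frozen}). The term $\|1_{A'_n}\|$ accounts for changes of $L_n$ outside $\psi_0^{-1}A'_n$, which at time $t$ can occur only in $\psi_t^{-1}A'_n$.

Suppose that $\|Q\|$, $\|u_n\|$ and $\|u_{n+1}\|$ are all at most $\beta$. We claim that
\begin{equation}\label{boot}
\|f_n\|\le\kappa_n\quad\mbox{and}\quad\|u_{n+1}\|<\beta\,.
\end{equation}
By (\ref{rel}), both $\|h_n\|$ and $\|\Phi_n[L_n]\|$ are at most $2\beta$. So (\ref{i1}) gives $\|(p_n,f_n)\|\le\frac12\min(\delta_n,\kappa_n)$. This proves the first half of the claim, and it shows that $\|q_n\|\le\delta_n$. The left side of (\ref{i2}) is now at most $3\beta$, whence $\|L_n\|\le2\delta_n$. By (\ref{rel}), the left side of (\ref{i3}) is then at most $3\delta_n$. Therefore $\|u_{n+1}\|\le3\delta_n<\beta$, as claimed.

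Choose $\tau>0$ with $\|Q\|_\tau\le\beta$ and $\|u_0\|_\tau\le\beta$. Suppose that $\|u_n\|_\tau\le\beta<\|u_{n+1}\|_\tau$ for some $n$. Then $\|u_{n+1}\|_\sigma=\beta$ for some $\sigma<\tau$, which contradicts (\ref{boot}). Hence $\|u_n\|_\tau\le\beta$ for all $n$, and (\ref{boot}) with $\sigma=\tau$ gives (ii).

\vi
{\em Step 6: proof of (iii).} Since $\rho_m\to0$, the maps $\psi$ and $\psi'$ agree on every $c_j$ and $\ell_j$. So they define the same operators $P_{n,m}$ on $W$. As $u_n=P_{n,m}u_m$, (\ref{modulus}) gives $d(u_n\circ\psi,u_n\circ\psi')\le2^{n-m}\rho_n$ for all $m>n$. Thus they agree on every $u_n$ as well.

\vi
{\em Step 7: proof of (iv).} We may assume $\eps'_n\le\rho_n$. On $Z[f]$, define $h'_n$ and $P'_n$ with $f'_n$ in place of $f_n$, keeping the same $c_n$ and $\ell_n$. Then $d(P'_mu_{m+1},u_m)=d(h_m,h'_m)$. By uniform continuity we can choose $\eps_m$, independently of $Z,f,f'$, such that $d(f_m,f'_m)\le\eps_m$ implies
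$$d(P'_{n,m+1}u_{m+1},P'_{n,m}u_m)\le2^{-m-1}\eps'_n\quad\mbox{for all }n\le m\,.$$
If this holds for all large $m$, the limits $u'_n=\lim_mP'_{n,m}u_m$ exist, and $d(u'_n,u_n)\le\eps'_n$ for all large $n$.

By (\ref{limit}), and (\ref{modulus}) for $P'$, we also have $u'_n=\lim_mP'_{n,m}u_m^*$. The law described in $(*)$ does not depend on $f$. Hence $Z$ and the processes $c_n,\ell_n,u'_n$ have the joint law which defines $Z[f']$. Finally $u_n=\lim_mP_{n,m}u'_m$ by (\ref{modulus}), so these processes generate $Z[f]$ over $Z$. This gives the isomorphism, by a formula which does not involve $(\eps'_n)$. \qed

\begin{prop}\label{lock}
A lock exists.
\end{prop}
{\bf Proof:} Put $Z_0=Z$ and $Z_1=Z_0[(1_{E_n})]$, with $\kappa_n=2^{-n}$. Suppose that $Z_j$ has been built, with observables $w_n^{(j)}$ and numbers $\rho_n^{(j)}$. Put $Z_{j+1}=Z_j[(w_n^{(j)})]$, with $\kappa_n=\rho_n^{(j)}$. Choose the entropy bounds $\zeta_j$ so that their sum is less than $1/10$. Let $\Theta$ list all the $w_n^{(j)}$. Then $Z\langle\bE\rangle$ is the inverse limit of the $Z_j$, and it is FIID over each of them.

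Axioms (A1) and (A2) follow from (i) and (ii). Suppose that a deformation fixes $Z_{j-1}$. By (ii) for $Z_{j+1}$, there is $\tau>0$ with $\|w_n^{(j)}\|_\tau\le\rho_n^{(j)}$ for all $n$. By (iii) for $Z_j$, the deformation fixes $Z_j$. This proves (A3).

For (A4), fix $j$ and apply (iv) to $Z_j,Z_{j-1},\dots,Z_1$ in this order. We obtain a positive sequence $(\eps_n^{(j)})$ with the following property. If $\mu(E_n\triangle E'_n)\le\eps_n^{(j)}$ for all large $n$, then the isomorphisms of (iv) identify the first $j$ levels of the two towers, one after the other. These isomorphisms do not depend on $j$. So $\eps_n=\min_{1\le j\le n+1}\eps_n^{(j)}$ is as required. \qed

\section{The Proof of the Theorem}
All the systems below are locked. They extend $\Omega$, so they are essentially free. Proposition \ref{cancel} with trivial $B'$ shows that they have no nontrivial Bernoulli direct factor. Applied in both directions, it gives the last assertion of (c). It remains to prove (a) and (b).

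\vi
{\bf Proof of (a):} Fix a sequence $(D_n)$ of Borel subsets of $\Omega\times\bt^\Gamma$ which generates the Borel $\sigma$-algebra and repeats each of its terms infinitely often. Let $\Lambda$ be a countably infinite torsion-free abelian group. Its dual $K$ is compact and connected, so the path component of the identity is dense in $K$.

Let $K$ act on $X=\Omega\times K^\Gamma$ by multiplying all coordinates of $K^\Gamma$ by the same element. For $\chi\in\Lambda$, the function $(\omega,x)\mapsto\chi(x_e)$ is an eigenfunction of modulus one. Put
$$E_n^\chi=\big\{(\omega,x):\big(\omega,(\chi(x_gx_e^{-1}))_{g\in\Gamma}\big)\in D_n\big\}\,.$$
These sets are $K$-invariant and generate $X/K$. Let $Y_\Lambda$ be the locked system defined by the sequences $\bE^\chi$, $\chi\in\Lambda$. No choice depending on $\Lambda$ was made, so isomorphic groups give isomorphic systems.

The action of $K$ preserves every $E_n^\chi$, so it extends to a continuous faithful action on $Y_\Lambda$. Let $(\alpha_t)$ be a path in $\Aut(Y_\Lambda)$ starting at the identity. By Proposition \ref{paths}, the path $\bar\alpha_t^{-1}\alpha_t$ is constant, and so $\alpha_t\in K$. It follows that
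$$\Aut_0(Y_\Lambda)=K=\widehat\Lambda\,.$$
By Pontryagin duality, $Y_\Lambda\cong Y_{\Lambda'}$ if and only if $\Lambda\cong\Lambda'$.

If the underlying set of $\Lambda$ is $\bn$, then the Haar measure of $K\subset\bt^\bn$ is a Borel function of $\Lambda$. It is therefore the image of Lebesgue measure under a map $[0,1]\to\bt^\bn$ which is jointly Borel in $\Lambda$ and the point. Since $\Theta$ is Borel, we get a Borel map $\Lambda\mapsto\varphi_\Lambda\in\cF$ such that $\varphi_\Lambda$ generates a copy of $Y_\Lambda$.

Paolini and Shelah \cite{PS} proved that {\em the isomorphism relation of the countable structures of any countable language Borel reduces to that of countable torsion-free abelian groups.} The isomorphism relation of countable graphs is complete analytic \cite{FS}. This proves (a). \qed

\vi
{\bf Proof of (b):} Let $\mathbb P$ be the set of primes, and let $S_p$ be the dual of $\bz[1/p]$. For $I\subset\mathbb P$ put $K_I=\prod_{p\in I}S_p$, and let $K=K_{\mathbb P}$.

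We first need a base of small entropy on which $K$ acts. Take a dense sequence $(k_i)$ in $K$, and a measure on $\bn$ of full support and entropy less than $1/10$. Consider the transformation
$$(y,k)\mapsto(\mbox{shift of }y,\;k\,k_{y_0})$$
of $\bn^\bz\times K$. It is mixing, because $|\mathbb E\chi(k_{y_0})|<1$ for every nontrivial character $\chi$. By Rudolph's theorem \cite{R}, {\em a weakly mixing compact group extension of a Bernoulli shift over $\bz$ is Bernoulli.} So our transformation is isomorphic to a Bernoulli shift $L^\bz$ of entropy less than $1/10$. Multiplication in the second coordinate gives an action of $K$ on $L^\bz$ which commutes with the shift and has an eigenfunction of modulus one for each character.

We transfer this action to $\Gamma$ as in \cite{B3}. Take an aperiodic translation of $\Omega$ onto itself, such as a generator of a free $F_2$-action. For each $\omega$, its orbits divide $\Gamma\omega$, and hence $\Gamma$, equivariantly into copies of $\bz$. Let $K$ act on $X=\Omega\times L^\Gamma$ by acting on the letters along each of these copies. This action preserves the measure, is continuous, commutes with $\Gamma$, is trivial on $\Omega$ and has the required eigenfunctions.

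Let $\chi_p\in\widehat K=\bigoplus_q\bz[1/q]$ be the element $1$ of $\bz[1/p]$, and let $e_p$ be its eigenfunction. Let $U:\Omega\to[0,1]$ be uniformly distributed. For $s\in\mathbb R^{\mathbb P}$ define $\bE(s)$ as follows. For a prime $p$,
$$E_p(s)=\{\operatorname{Im}e_p>0\}\cap\{U\le s_p\}\,.$$
The other terms do not depend on $s$. They run through a countable family of $K$-invariant sets generating $X/K$, repeating each set infinitely often. Put $Y_s=X\langle\bE(s)\rangle$. We have $\mu(E_p(s)\triangle E_p(s'))\le|s_p-s'_p|$, so (A4) gives
\begin{equation}\label{hom}
(s_p-s'_p)/\eps_p\to0\quad\Longrightarrow\quad Y_s\cong Y_{s'}\,.
\end{equation}

Say that $I$ is {\em admissible} for a system $Y$ if $K_I$ embeds continuously in $\Aut(Y)$. This depends only on the isomorphism class of $Y$. The set $I=\{p:s_p<0\}$ is admissible for $Y_s$, because $K_I$ preserves every $E_n(s)$. In the other direction, we claim that
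\begin{equation}\label{adm}
I\mbox{ is admissible for }Y_s\quad\Longrightarrow\quad\{p\in I:s_p>1\}\mbox{ is finite}\,.
\end{equation}

Let $\alpha:K_I\to\Aut(Y_s)$ be a continuous embedding. Its image lies in $\Aut_0(Y_s)$, so Proposition \ref{paths} gives a continuous homomorphism $\bar\alpha:K_I\to K$. There is no nonzero homomorphism $\bz[1/p]\to\bz[1/q]$ for $p\ne q$. Hence the dual of $\bar\alpha$ is diagonal, and for $p\in I$ it multiplies $\bz[1/p]$ by some $r_p\in\bz[1/p]$. If $r_p=0$, then $\bar\alpha$ is trivial on $S_p$. By Proposition \ref{paths}, every path from the identity in $\alpha(S_p)$ would then be constant, contrary to the injectivity of $\alpha$. So $r_p\ne0$.

Let $k(t)$ be the element of $K_I$ whose $p$-th coordinate is the character $m\mapsto\exp(2\pi i\,mpt/r_p)$ of $\bz[1/p]$. Then $\psi_t=\alpha(k(t))$ is a deformation of $Y_s$, and
$$e_p\circ\psi_t=\exp(2\pi i\,pt)\,e_p\qquad(p\in I)\,.$$
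At time $1/(2p)$ the function $e_p$ has changed sign. So $\|1_{E_p(s)}\|_\tau=1$ whenever $p\in I$, $s_p>1$ and $\tau\ge1/(2p)$. By (A2) there are only finitely many $p\in I$ with $s_p>1$. This proves (\ref{adm}).

For comeager many $s$ the set $I=\{p:s_p<0\}$ is infinite. For such an $s$, (\ref{adm}) shows that $\{s':Y_{s'}\cong Y_s\}$ is meager. Hence there is no comeager set of parameters on which all the $Y_s$ are isomorphic.

By (A1), $Y_s$ has a generating observable of entropy less than $3/10<\log2$. Seward \cite{S} proved that {\em an ergodic action on a nonatomic space which has such a generator has a generating partition into two sets.} Thus $Y_s\cong Y_\varphi$ for some $\varphi\in\cF_2$. The set of such pairs $(s,\varphi)$ is analytic. By the Jankov--von Neumann theorem \cite[18.1]{K}, we can choose $\varphi=\varphi_s$ as a Baire measurable function of $s$.

Suppose that a Borel map $F$ classifies $\cong$ on $\cF_2$ by countable structures. After rescaling the coordinates, the relation on the left of (\ref{hom}) is the orbit relation of $c_0$ acting on $\mathbb R^\bn$ by translations. This action is turbulent, and Hjorth's theorem \cite[Chapter 3]{H} says that {\em a Baire measurable map which sends each orbit of a turbulent action into one isomorphism class of countable structures sends a comeager set into one isomorphism class.} Applying this to $s\mapsto F(\varphi_s)$, we get a comeager set on which all the $Y_s$ are isomorphic. This contradiction proves (b). \qed

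\end{document}
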